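\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{rema}[defi]{Remark}
\newenvironment{dem}{\noindent{\it Proof $-$ }}{\hfill$\Box$\vskip 4mm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
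\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\huge\bf Regulators of anticyclotomic Hecke\\[2mm] characters of a CM field}\\[6mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}{\Large\bf R\'esum\'e}\end{center}
\noindent Soit $\chi$ un caract\`ere de Hecke anticyclotomique d'ordre infini d'un corps CM de
degr\'e quelconque, soumis \`a une condition de parit\'e. Nous exprimons le premier coefficient
non nul de $L(\chi,s)$ en $s=0$, \`a un facteur alg\'ebrique pr\`es, comme le produit d'une
p\'eriode CM et d'un d\'eterminant de r\'egulateurs d'extensions de motifs de Nori.

\begin{center}{\Large\bf Abstract}\end{center}
\noindent Let $\chi$ be an anticyclotomic Hecke character of infinite order of a CM field of
any degree, subject to a parity condition, and let $r$ be the order of vanishing of $L(\chi,s)$
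at the near-central point $s=0$. We construct $r$ extensions of Nori motives and prove that the
leading term is an algebraic multiple of a CM period times the determinant of their regulators.
This is the formula predicted by Beilinson. There is no bound on $r$. The determinant comes from
a second theorem: the regulators act rationally on the coherent cohomology of a quaternionic
Shimura variety, as predicted by Prasanna--Venkatesh and Horawa.

\section{Introduction}

The non-critical values of Hecke $L$-functions of an imaginary quadratic field are governed by
the elliptic polylogarithm \cite{BL}. Its specialisations at torsion points, the Eisenstein
classes, have the regulators required by Beilinson's conjecture \cite{Be}. This is Deninger's
theorem \cite{Den}.\\

Blotti\`ere \cite{Bl} asked how much of this survives for abelian schemes of relative dimension
$g\geq2$. He identified the topological polylogarithm with Levin's currents \cite{Le}, and the
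last of his questions is whether the Eisenstein classes generate the image of the regulator.
For a CM abelian variety over a number field they do not, since their Hodge realisations lie in
a group $\Ext^{2g-1}$ of mixed Hodge structures, which is zero. The equivariant classes of
Kings and Sprang \cite{KS} reach the critical values, for which Deligne's conjecture is now
known \cite{Sh2,Bla,Kuf}. For the non-critical values of a CM field of higher degree, two
questions remain.

\begin{center}
\begin{tabular}{cp{12cm}}
$(Q_1)$ & Which extension classes replace the Eisenstein classes?\\
$(Q_2)$ & When the $L$-function vanishes to order $r$, why is its leading term an $r\times r$
determinant?
\end{tabular}
\end{center}

The theorems on products of modular curves and on Hilbert modular surfaces \cite{Be,Ki} bear on
certain characters of quartic CM fields. There is numerical evidence for Jacobi sums \cite{Ot},
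and in rank two at a near-central point \cite{ABH}. We know of no published formula for a
general CM field.\\

We answer both questions at the near-central point for anticyclotomic characters. Let $E$ be a
CM field with maximal totally real subfield $F$. Let $\chi$ be a unitary Hecke character of $E$
of infinite order, trivial on $\A_F^\times$, and let $M$ be its motive. Let $\Sigma$ be the set
of infinite places at which $\chi$ is trivial and $J$ its complement. Then $L(\chi,s)$ vanishes
at $s=0$ to order $r=|\Sigma|$, which can be any integer less than $[F:\Q]$. We assume:
\begin{center}
(H)\quad $|J|$ is even, or $\chi_v\neq1$ for some finite place $v$ of $F$ that does not split in $E$.
\end{center}
The main result (Theorem \ref{main}) provides classes $e_1,\dots,e_r\in\Ext^1(\one,M(1))$ such that
\[
L^{(r)}(\chi,0)\ \in\ \Qb^\times\cdot\Omega(\chi)\cdot
\det\big(\reg_\sigma(e_i)\big)_{\sigma\in\Sigma,\ 1\leq i\leq r},
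\]
where $\Omega(\chi)$ is the CM period prescribed by Beilinson's conjecture.

This is less than the full conjecture in the following respects. The $e_i$ are extensions of
mixed motives, as in Scholl's formulation \cite{Sc}, and we do not lift them to $K$-theory. We do
not prove that they are integral, nor do we bound the group of integral classes from above.
Finally, the formula holds up to an algebraic factor.\\

The $e_i$ come from special divisors with coefficients on an orthogonal Shimura variety,
evaluated at CM points. The idea of multiplying a binary theta series by a definite one, so as
to reach CM values of Green functions, is due to Viazovska \cite{V} and Ehlen \cite{Eh}; see also
\cite{DL}, and \cite{Br,BY,Li} over totally real fields. Our comparison of two Green functions
follows an idea of Ehlen and Sankaran \cite{ES}. To answer $(Q_2)$ we run the same construction
a second time, in coherent cohomology, with Cauchy kernels in place of Green functions. This
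uses a Dolbeault variant of the forms of Kudla and Millson \cite{KM} (compare \cite{FM,RY}),
which restricts to Shimizu's theta kernel \cite{Shz}. Each $e_i$ then acts rationally, by a
contraction, on an exterior algebra of cohomology classes (Theorem \ref{action}). This is a
quaternionic form, for CM forms of partial weight one, of the archimedean motivic action
conjectured in \cite{PV} and \cite[Appendix A]{Ho}. The product of $r$ contractions is a
determinant, and Waldspurger's formula compares it with the $L$-value.\\

Section 2 fixes the periods and regulators. Section 3 introduces the numbers which link the two
constructions. Section 4 shows that they are regulators. Sections 5 and 6 show that they act
rationally on coherent cohomology. The formula is deduced in Section 7.

\subsection*{Notations and conventions}

We view $\Qb$ inside $\C$ and write $x\sim y$ if $x\in\Qb^\times y$. All $L$-functions are
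unitarily normalised and have no Gamma factors. We write $d=[F:\Q]$, $\OO$ for the integers of
$F$, $\eta$ for the character of $E/F$, $\Nm$ for the norm and $E^1$ for its kernel.

We extend the real embeddings of $F$ to a CM type $\Phi=\Sigma\sqcup J$ in such a way that
\[
\chi_\infty(z)=(z/\bar z)^j:=\prod_{\nu\in J}(z_\nu/\bar z_\nu)^{j_\nu},\qquad j_\nu\geq1 .
\]
The letter $\sigma$ denotes an element of $\Sigma$ and $\nu$ an element of $J$. We put $j_\sigma=0$
and $|j|=\sum j_\nu$, and we let $l=(j_\nu-1)_{\nu\in J}$. The set $J$ is non-empty because $\chi$
has infinite order. We assume (H) and $r\geq1$, so that $d\geq 2$. By Hilbert 90,
$\chi(z)=\chi^1(z/\bar z)$ for a character $\chi^1$ of $E^1\backslash E^1(\A)$.

For $\tau=u+iv\in\hh^d$ and $m\in F$ we put $q^m=\exp(2\pi i\,\mathrm{Tr}(m\tau))$. Fourier
expansions are written $f(\tau)=\sum f_m(v)q^m$, whether or not $f$ is holomorphic.

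\section{Periods and regulators}

\subsection{CM periods}

Subsets of $\Phi$ and multi-indices are viewed as formal sums of embeddings of $E$. Shimura's
period symbol $p(\cdot,\cdot)$ is a bilinear map from such sums to $\C^\times/\Qb^\times$, with
$p(\bar\alpha,\alpha')=p(\alpha,\bar\alpha')=p(\alpha,\alpha')^{-1}$. We use two of its properties
\cite[Thms 32.5 and 32.12]{Sh2}.

First, let $A_{\Phi'}$ be an abelian variety over $\Qb$ of CM type $\Phi'$. The $\rho$-eigenline of
$H^1_{dR}(A_{\Phi'})$ is that of $H^1(A_{\Phi'},\Qb)$ multiplied by $\pi\,p(\rho,\Phi')$ if
$\rho\in\Phi'$, and by $p(\rho,\Phi')$ otherwise. For $T\subset\Phi$, let $\Phi_T$ be obtained from
$\Phi$ by conjugating the elements of $T$, and put
$\mathbf N_T=\Hom_E(H_1(A_\Phi),H_1(A_{\Phi_T}))$. For $\rho\in\Phi$, the $\rho$-line of
$\mathbf N_T$ has Hodge type $(1,-1)$ if $\rho\in T$ and $(0,0)$ otherwise. On this line
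\begin{equation}\label{per}
\text{de Rham structure}=\pi^{\one_T(\rho)}\,p(2\rho,T)\cdot\text{Betti structure}.
\end{equation}

Second, let $\lambda$ be a unitary Hecke character with
$\lambda_\infty(z)=\prod_{\rho\in\Phi'}(z_\rho/|z_\rho|)^{m_\rho}$, the $m_\rho$ being odd and
positive. Then
\begin{equation}\label{crit}
L(\lambda,\tfrac12)\in\pi^{\sum(m_\rho+1)/2}\;p\big(\textstyle\sum m_\rho\rho,\Phi'\big)\,\Qb .
\end{equation}

\subsection{The motive of $\chi$}\label{motive}

Motives are Nori motives with coefficients in $\Qb$ \cite{HM}. Relative cohomology, cohomology
with supports and their exact sequences are motivic. A motive over a number field has a Hodge
realisation at each complex embedding. Hodge classes on abelian varieties over $\Qb$ are
absolute Hodge \cite{De2}, and they define morphisms of motives \cite{An,Ar}.

At a small level, the zero-dimensional Shimura variety of $E^1$ is the spectrum of a ring class
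field $H_0$ of $E$. Its complex points above $\rho\in\Phi$ are indexed by a finite quotient
$\mathcal T$ of $E^1\backslash E^1(\A_f)$. It carries a motive $\mathbf N$ of rank one over $E$,
isomorphic to $\mathbf N_{\{\rho\}}$ at these points. Put
$\mathbf N^j=\bigotimes_\nu(\mathbf N\otimes_{E,\nu}\Qb)^{\otimes j_\nu}$. The Betti realisation of
$\Res_{H_0/E}\mathbf N^j$ at $\rho$ consists of the functions $f$ on $E^1(\A_f)$ of the given level
with $f(\gamma t)=\gamma^jf(t)$ for $\gamma\in E^1$. The Hecke action cuts out a direct factor $M$
of rank one, the projection being
\begin{equation}\label{proj}
f\mapsto\sum_{t\in\mathcal T}\chi^1(t)f(t).
\end{equation}
By Shimura reciprocity, $M$ is the motive of $\chi$ or of $\chi^{-1}$, according to the
normalisation of class field theory. These two characters are exchanged by $\mathrm{Gal}(E/F)$
and have the same $L$-function, so the choice does not matter.

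\subsection{The regulator and Beilinson's formula}

At $\sigma\in\Sigma$ the realisation $M_\sigma$ has type $(0,0)$. Given an extension
$e\in\Ext^1(\one,M(1))$ of motives over $E$, the element $1$ has a unique lift to $F^0$ and a
unique lift to $\bar F^0$ in its realisation at $\sigma$. The difference of the lifts lies in
$M_\sigma\otimes\C$.

\begin{defi} $-$ We let $\reg_\sigma(e)\in\C$ be the coordinate of this difference in a fixed
basis of the $\Qb$-line $M_\sigma$. We put $\reg=(\reg_\sigma)_{\sigma\in\Sigma}$ and
$\Omega(\chi)=\pi^{|j|}\,p(2j,J)$.
\end{defi}

For the Kummer extension of $x\in E^\times$ this recipe gives $\pm\log|\sigma(x)|^2$. The target
$\C^\Sigma$ of $\reg$ is the Deligne cohomology of $\Res_{E/\Q}M(1)$, that is, the cokernel of
$F^1M_{dR}\otimes\C\to M_B^+\otimes\C$. Here $M_B^+$ has one basis vector for each infinite place,
and $F^1M_{dR}$ has one for each $\nu\in J$. By \eqref{per}, the latter is
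$\pi^{j_\nu}p(2j,\nu)$ times the Betti vector. So Beilinson's formula \cite{Be} reads
$L^{(r)}(\chi,0)\sim\Omega(\chi)\det(\reg_\sigma(e_i))$.

\section{Eichler integrals and relations}

\subsection{The automorphic data}\label{data}

Choose a unitary Hecke character $\psi$ of $E$ with $\psi_\infty(z)=(z/|z|)^{-j}$ whose restriction
to $E^1(\A)$ is $(\chi^1)^{-1}$. Any character of this infinity type can be so corrected by one of
finite order, because $E^1\backslash E^1(\A_f)$ embeds in the component group of the idele class
group. The values of $\psi$ on finite ideles are algebraic.

Let $\Pi$ be the cuspidal representation of $GL_2(\A_F)$ induced from $\psi$. It has weight
$\kappa=1+j$, and $L(\mathrm{Ad}\,\Pi,s)=L(\eta,s)L(\chi,s)$. It is square integrable at $J$, and at
the non-split finite places with $\chi_v\neq1$. By (H) there is a quaternion algebra $B\supset E$,
split at $\Sigma$ and ramified at $J$, to which $\Pi$ has a Jacquet--Langlands transfer $\Pi_B$.
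This is our only use of (H).

Let $S$ be a finite set of finite places, containing a non-split place and all places where $E$,
$\psi$ or $B$ ramifies. Let $\widehat\OO_B^S$ be a maximal order away from $S$. Choose a compact
open subgroup $K=K_S\times(\widehat\OO_B^S)^\times$ of $B_f^\times$ such that $\Pi_B^K\neq0$ and
$U:=\Nrd K_S\subset\Nm\OO_{E,S}^\times$. Choose $a\in F_S^\times$ with $\eta(a)=-1$, and
$\gamma_0\in B_S^\times$ with $\Nrd\gamma_0=a$. For a finite idele $n$ put
\[
W(n)=\one_{aU}(n_S)\sum_{\mathfrak b}\psi(\mathfrak b),
\]
where $\mathfrak b$ runs over the integral ideals of $E$ whose norm is the prime-to-$S$ part of $(n)$.

Let $N_f$ be the quadratic space $(\A_{E,f},a\Nm)$. We define two Schwartz functions, on $N_f$ and
on $B_f$, both of which vanish at $0$:
\[
\varphi_N=\psi^{-1}\one_{\OO_{E,S}^\times\cap\Nm^{-1}U}\otimes\one_{\widehat\OO_E^S},\qquad
\varphi_B=\one_{\gamma_0K_S}\otimes\one_{\widehat\OO_B^S}.
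\]
Measures at finite places give compact open subgroups rational volume. For $y\in\A_{E,f}^\times$
and $f\in\Pi_B^K$ we have
\begin{align}
\int_{E^1(\A_f)}(\varphi_N\psi)(ty)\,dt&=C_N\,W(a\Nm y),\label{WN}\\
\int_{\Nrd y'=n}\varphi_B(y')\,\Pi_B(y')f\,dy'&=C_B\,|n|_f^{-1/2}\,W(n)\,\Pi_B(\gamma_0)f,\label{WB}
\end{align}
with constants $C_N,C_B\in\Qb^\times$. At $S$ both formulas follow from the definitions. Away from
$S$, the first counts ideals of given norm, and the second gives the eigenvalue of the Hecke
operator $T(n)$.

\subsection{The Eichler integrals}

Let $F^{[\sigma]}$ be the set of elements of $F$ which are negative at $\sigma$ and positive at all
other real places. Put $\beta(x)=\int_1^\infty e^{-xt}\,dt/t$ and
\[
G_\sigma(\tau)=\sum_{n\in F^{[\sigma]}}W(n)\,n^{j/2}\,\beta(4\pi|n_\sigma|v_\sigma)\,q^n .
\]
As $\eta(a)=-1$, there is an $a_\sigma\in F^{[\sigma]}$ of the form $a\Nm b_\sigma$, with $b_\sigma$ a
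finite idele of $E$. Let $N_\sigma$ be $E$ with the form $Q=a_\sigma\Nm$. We identify its finite
adelic completion with $N_f$ by $y\mapsto b_\sigma y$.

\begin{lemma}\label{binary} $-$ The function $G_\sigma$ is not zero, and for some
$C_\sigma\in\Qb^\times$,
\[
\sum_{t\in\mathcal T}\chi^1(t)\sum_{y\in N_\sigma}\varphi_N(t^{-1}y)\,y^j\,
\beta(4\pi|Q(y)_\sigma|v_\sigma)\,q^{Q(y)}=C_\sigma G_\sigma .
\]
\end{lemma}

\begin{dem} By the Hasse norm theorem, each $n\in F^{[\sigma]}$ with $W(n)\neq0$ is of the form $Q(y)$.
These $y$ form one $E^1$-orbit. Unfolding and using \eqref{WN}, we find that the coefficient of
$n$ on the left is a constant multiple of $y^j\psi_f(y)^{-1}W(n)=(n/a_\sigma)^{j/2}W(n)$.

For each prime $\mathfrak p$ in a suitable ray class, there is an $n\in F^{[\sigma]}$ with $n_S\in aU$
whose prime-to-$S$ part is $\mathfrak p$. The product formula for $\eta$ shows that
$\mathfrak p=\mathfrak P\bar{\mathfrak P}$ splits. Then $W(n)=0$ only if $\chi(\mathfrak P)=-1$. By
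Hecke's equidistribution theorem, such primes have density zero.
\end{dem}

\subsection{Relations}

Let $P=F^4$ with the sum of squares, and $I=(\frac12\OO/\OO)^4$. For $\mu\in I$, let $\varphi_\mu$ be
the characteristic function of $\mu+\widehat\OO^4$, and put
$\theta_\mu=\sum_{x\in P}\varphi_\mu(x)q^{Q(x)}$. These forms have weight $2$. They are the second
order theta constants of a principally polarised abelian variety depending on $\tau$, so they
have no common zero on $\hh^d$.

Fix a principal congruence subgroup $\Gamma\subset SL_2(\OO)$ which fixes $\varphi_N$, $\varphi_B$ and
the $\varphi_\mu$ in the Weil representations. Let $\Lambda^+$ consist of $0$ and the totally positive
Fourier indices for $\Gamma$, and let $\mathcal R$ be the ring of formal series
$\sum_{m\in\Lambda^+}b_mq^m$. Put $k=\kappa+2$, and let $\mathcal M\subset\mathcal R$ be the space of
holomorphic modular forms of weight $k$ for $\Gamma$. It has a basis with algebraic Fourier
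coefficients \cite{Sh1}.

\begin{defi} $-$ A \emph{relation} is a finitely supported family
$c=(c_{\mu,m})_{\mu\in I,\,m\in\Lambda^+}$ of algebraic numbers which, as a linear form on
$\mathcal R^I$, vanishes on
\begin{center}
\emph{(R1)} the space $\mathcal M^I$,\qquad\emph{(R2)} the families $(\theta_\mu b)_\mu$ with
$b\in\mathcal R$.
\end{center}
A \emph{completion} of $G_\sigma$ is a family $h_\sigma=(h_{\sigma,\mu})\in\mathcal R^I$ of convergent
series such that each $\theta_\mu G_\sigma+h_{\sigma,\mu}$ transforms with weight $k$ under $\Gamma$.
We put $c(G_\sigma)=c(h_\sigma)$.
\end{defi}

Completions exist by Proposition \ref{green} below. By (R1), the number $c(G_\sigma)$ does not
depend on the completion.

\begin{prop}\label{span} $-$ The vectors $(c(G_\sigma))_{\sigma}$, for $c$ a relation, span
$\C^\Sigma$ over $\C$.
\end{prop}

\begin{dem} Suppose that $\sum x_\sigma c(G_\sigma)=0$ for all $c$. Put $G=\sum x_\sigma G_\sigma$ and
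$h=\sum x_\sigma h_\sigma$.
\begin{itemize}
\item[a)] The relations form the kernel of a $\Qb$-linear map. Their annihilator in
$\mathcal R^I$ is the image of its transpose, namely $\mathcal M^I+(\theta_\mu)\mathcal R$. After
changing $h$ by an element of $\mathcal M^I$, we thus have $\theta_{\mu'}h_\mu=\theta_\mu h_{\mu'}$.
Since the $\theta_\mu$ have no common zero, the quotients $h_\mu/\theta_\mu$ glue to a holomorphic
function $b$ on $\hh^d$. The function $\widetilde G=G+b$ transforms with weight $\kappa$.

\item[b)] By Lemma \ref{binary}, $\vartheta_\sigma=v_\sigma^2\,\partial G_\sigma/\partial\bar\tau_\sigma$
is a non-zero theta series of $N_\sigma$ with the harmonic polynomial $y^j$. At every cusp it has
an expansion $v_\sigma\sum_{n\in F^{[\sigma]}}w(n)e^{-4\pi|n_\sigma|v_\sigma}q^n$, with $w$ of
polynomial growth on a lattice. Subtract from $\widetilde G$ the termwise primitives of these
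expansions, formed with $\beta$. What remains is holomorphic, and is invariant under a lattice of
translations and a subgroup of finite index of the units. By Koecher's principle its non-zero
Fourier indices are totally positive. Its constant term vanishes because $\kappa$ is not parallel.
So $\widetilde G$ decreases rapidly at all cusps.

\item[c)] The function $\overline{\vartheta_\sigma}/v_\sigma$ is holomorphic in $\tau_\sigma$. By
Stokes' theorem, $v_\sigma^2\,\partial\widetilde G/\partial\bar\tau_\sigma=x_\sigma\vartheta_\sigma$ is
therefore orthogonal to $\vartheta_\sigma$ for the Petersson product. Hence $x_\sigma=0$.
\end{itemize}
\end{dem}

\section{The extension classes}

\subsection{Orthogonal Shimura varieties}

Let $(V,Q)$ be a quadratic space over $F$, with $(x,x)=2Q(x)$. Suppose that it has signature
$(\dim V-2,2)$ at the places of a non-empty set $\Sigma_V\subset\Sigma$, and is positive definite at
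the other real places. In particular $V$ is anisotropic. Its symmetric domain $D$ parametrises
families of isotropic lines $\C w_\sigma\subset V\otimes_{F,\sigma}\C$, for $\sigma\in\Sigma_V$, with
$\|w_\sigma\|^2:=-(w_\sigma,\bar w_\sigma)>0$. The quotient $Y$ of $D$ by a neat congruence subgroup
is smooth and projective, and has a canonical model over $\Qb$. It carries a variation of Hodge
structure $V$ of weight $0$, with $F^1=\bigoplus\C w_\sigma$. We use the following facts about these
Shimura varieties of abelian type; see \cite[2.3]{De1}, \cite{De2}, \cite{M1} and \cite[\S3]{M2}.

\begin{itemize}
\item[(S1)] On a finite \'etale cover of $Y$, the variation $V$ is a direct factor of $\End(H_1)$ of
an abelian scheme over $\Qb$. So its fibres are abelian motives, and $V\otimes\OO_Y$, with its
filtration, connection, $F$-action and quadratic form, has a model over $\Qb$. This model is
functorial in $V$.
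\item[(S2)] Let $\Sigma_V=\{\sigma\}$ and $\alpha\in\mathrm{Aut}(\C)$. Let $V'$ be the space with the
same finite adelic completion as $V$, and with $\alpha\sigma$ as its indefinite place. Conjugation
of motives with level structure identifies the $\alpha$-conjugate of the adelic Shimura variety of
$V$, and of its family of motives, with those of $V'$.
\end{itemize}

For $x\in V\setminus\{0\}$ put
\[
s_\sigma=(x,w_\sigma),\qquad R_\sigma(x)=2|s_\sigma|^2/\|w_\sigma\|^2,\qquad
D(x)=\{s_\sigma=0\text{ for all }\sigma\in\Sigma_V\}.
\]
Thus $D(x)$ is the locus where $x$ is a Hodge class. It is empty unless $Q(x)$ is totally
positive, and its image in $Y$ is defined over $\Qb$.

Let $L_j(V)$ be the tensor product over $\nu\in J$ of the quotients of
$\Sym^{j_\nu}(V\otimes_{F,\nu}\Qb)$ by the multiples of the dual quadratic form. Let
$x^{[j]}\in L_j(V)$ be the image of $\bigotimes x^{j_\nu}$. Its coordinates are harmonic polynomials
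in $x$. The local system $L_j(V)$ is unitary, of Hodge type $(0,0)$. Orthogonal projection
$x\mapsto y$ to a non-degenerate subspace induces a map on $L_j$ which sends $x^{[j]}$ to $y^{[j]}$.
The same notation applies with $l$ in place of $j$.

\subsection{Green functions}

Take $V=N_\sigma\oplus P$, so that $\Sigma_V=\{\sigma\}$, and write $L=L_j(V)$. By strong
approximation, $L$ has no non-zero flat section on any finite cover of $Y$. Let $Y_\sigma$ be the
adelic Shimura variety of $SO(V)$, at a small level which is independent of $\sigma$ and fixes the
functions $\phi_\mu=\varphi_N\otimes\varphi_\mu$. The formula
\[
Z_{\mu,m}=\sum_{Q(x)=m}\phi_\mu(h^{-1}x)\,D(x)\otimes x^{[j]}\qquad\text{on }D\times\{h\}
\]
defines a divisor on $Y_\sigma$ with coefficients in $L$.

The plane $N_\sigma$ gives CM points $z_t\in Y_\sigma$, for $t\in\mathcal T$, at which the motive is
$\mathbf N\oplus P$. They lie on no $Z_{\mu,m}$, because $\varphi_N(0)=0$. Let
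$\mathrm{pr}\colon L_{z_t}\to\mathbf N^j$ be the projection. It sends $(y+x')^{[j]}$ to $y^j$, for
$y\in N_\sigma$ and $x'\in P$.

\begin{prop}\label{green} $-$ The function $G_\sigma$ has a completion. For every relation $c$, the
divisor $Z_c=\sum c_{\mu,m}Z_{\mu,m}$ is cohomologically trivial. If $g_c$ is the $L$-valued function
with $dd^cg_c+\delta_{Z_c}=0$, then
\[
\sum_{t\in\mathcal T}\chi^1(t)\,\mathrm{pr}\,g_c(z_t)=-C_\sigma\,c(G_\sigma).
\]
\end{prop}

\begin{dem} Put
$\xi_{\mu,m}(v)=\sum_{Q(x)=m}\phi_\mu(h^{-1}x)\,\beta(2\pi v_\sigma R_\sigma(x))\,x^{[j]}$. Kudla's Green
equation \cite{Ku,BF} says that
\[
dd^c\xi_{\mu,m}(v)+\delta_{Z_{\mu,m}}=\Theta_{\mu,m}(v),
\]
where $\Theta_\mu=\sum\Theta_{\mu,m}(v)q^m$ is the Kudla--Millson theta form. This is a smooth closed
$L$-valued $(1,1)$-form on $Y_\sigma$, which transforms in $\tau$ with weight $3+j=k$.

Since $L$ is unitary and has no flat section, Hodge theory gives a unique decomposition
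$\Theta_\mu=H_\mu+dd^cA_\mu$ with $H_\mu$ harmonic. Both $H_\mu$ and $A_\mu$ have weight $k$. The
function $g_{\mu,m}=\xi_{\mu,m}(v)-A_{\mu,m}(v)$ satisfies
$dd^cg_{\mu,m}+\delta_{Z_{\mu,m}}=H_{\mu,m}$. So $H_{\mu,m}$ is the harmonic representative of
$Z_{\mu,m}$. It follows that $H_{\mu,m}$ and $g_{\mu,m}$ are independent of $v$, and that they vanish
unless $m$ is totally positive. In particular $H_\mu$ is a holomorphic modular form. By (R1), the
class of $Z_c$ is zero and $g_c=\sum c_{\mu,m}g_{\mu,m}$.

At $z_t$ we have $R_\sigma(y+x')=2|Q(y)_\sigma|$. Lemma \ref{binary} therefore gives
\[
\sum_t\chi^1(t)\,\mathrm{pr}\,A_\mu(\tau,z_t)
=C_\sigma\,\theta_\mu G_\sigma-\sum_m\Big(\sum_t\chi^1(t)\,\mathrm{pr}\,g_{\mu,m}(z_t)\Big)q^m .
\]
The left side has weight $k$. This exhibits a completion, and applying $c$ to it gives the formula.
\end{dem}

\subsection{Construction of the extensions}

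\begin{thm}\label{ext} $-$ The bases of the lines $M_\sigma$ can be chosen so that, for every
relation $c$, there is an $e(c)\in\Ext^1(\one,M(1))$ with $\reg_\sigma(e(c))=c(G_\sigma)$ for all
$\sigma\in\Sigma$.
\end{thm}

\begin{dem}
\begin{itemize}
\item[a)] Fix $\sigma_0\in\Sigma$. Let $Y'$ be a connected cover, as in (S1), of the component of
$Y_{\sigma_0}$ containing $z_1$. Let $z$ be a point above $z_1$, and $Z\subset Y'$ the preimage of the
support of $Z_c$. The variation $L$ is a direct factor of $\W=R^{2|j|}f_*\Qb(|j|)$, where $f$ is a
fibre power of the abelian scheme. The cohomology groups with coefficients in $\W$ used below are
motives. Indeed they are cut out of the cohomology of the total space of $f$ by the action of
multiplication by integers.

The fundamental group of $Y'$ is a cocompact lattice in a group locally isomorphic to $SO(4,2)$,
which is simple of real rank two. So $H^1(Y',\W)=0$ \cite[Ch.~IX]{Ma}, and we have an exact
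sequence
\[
0\to\frac{\W_z(1)}{H^0(Y',\W(1))}\to H^1(Y'\setminus Z,z;\W(1))\to H^2_Z(Y',\W(1))\to H^2(Y',\W(1)).
\]
By purity, the third term is $H^0(Z^{\mathrm{sm}},\W)$, a submotive of a sum of fibres of $\W$. The
divisor $Z_c$ is a $\Qb$-linear combination of Hodge classes in it, so it defines a morphism from
$\one$. Its image in the last term is zero, by Proposition \ref{green}.

The map $\W_z\to L_z\to\mathbf N^j$ is also given by Hodge classes. It kills $H^0(Y',\W)$, since $L$
has no flat section. Pulling back and pushing out, we obtain an extension $e'$ of $\one$ by
$\mathbf N^j(1)$. All the data are defined over a finite extension $H$ of $H_0$.

\item[b)] We compute the regulator of $e'$ at the given embedding. As $\W\to L$ is a morphism of
variations, we may work in $H^1(Y'\setminus Z,z;L(1))$. The forms $-\partial g_c$ and $\db g_c$ are
closed, with logarithmic poles, and both have residue $Z_c$. The first is holomorphic and the
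second antiholomorphic. As $L$ has type $(0,0)$, they give the lifts of $1$ to $F^0$ and $\bar F^0$.
Their difference $-dg_c$ is, up to a universal sign, the image of $g_c(z)\in L_z\otimes\C$. So the
regulator is $\pm\mathrm{pr}\,g_c(z_1)$.

\item[c)] Consider any embedding of $H$ above $\sigma\in\Sigma$. The divisor $Z_{\mu,m}$ is defined in
terms of Hodge classes and level structures. The points $z_t$ are defined by a decomposition of
the motive. Hodge classes are absolute, and the finite adelic data do not depend on $\sigma$. By
(S2), the conjugate of $(Y',L,Z_c,z)$ is thus a cover of a component of $Y_\sigma$, with its own
$L$, its divisor $Z_c$ for the same $c$, and a point above $z_t$. Here $t$ corresponds to the
induced embedding of $H_0$. As in b), the regulator of $e'$ there is $\pm\mathrm{pr}\,g_c(z_t)$.

\item[d)] Restrict scalars from $H$ to $E$, and pull back along $\one\to\Res_{H/E}\one$. Then push
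out along the trace to $\Res_{H_0/E}\mathbf N^j(1)$, divided by $[H:H_0]$, and along \eqref{proj}.
Call the result $e(c)$. By c) and Proposition \ref{green},
$\reg_\sigma(e(c))=\mp C_\sigma c(G_\sigma)$. The factor does not depend on $c$, and we absorb it in
the basis of $M_\sigma$.
\end{itemize}
\end{dem}

\section{Cauchy currents}

In this section $V=B\oplus P$, where $B$ carries the reduced norm. Thus $\Sigma_V=\Sigma$, and the
signature at these places is $(6,2)$. We fix an order on $\Sigma$ and a connected $Y$, and put
\[
\VV=\bigotimes_{\sigma\in\Sigma}\C w_\sigma\otimes L_l(V).
\]
Sections of this bundle are $L_l(V)$-valued functions, homogeneous of degree $-1$ in each
$w_\sigma$. It is defined over $\Qb$ by (S1). The subscript $B$ marks the corresponding objects for
the subspace $B$. ``Restriction'' means pull-back along $Y_B\to Y$, followed by the projection to
$\VV_B$.

\subsection{A vanishing lemma}

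\begin{lemma}\label{van} $-$ We have $H^{r-1}(Y,\VV)=0$.
\end{lemma}

\begin{dem} The domain and the hermitian bundle are products over $\Sigma$. So the
$\db$-Laplacian is the sum of the partial Laplacians, and it preserves multidegrees. A harmonic
form of pure multidegree and total degree $r-1$ has degree $0$ at some $\sigma$, and is then
holomorphic in that variable. Lift it to the compact quotient of the group. If it is non-zero,
it yields a unitary representation of $SO_0(6,2)$ with scalar lowest weight $1$. But a non-zero
scalar lowest weight of a unitary representation of $SO_0(n,2)$ is at least $(n-2)/2$ \cite{Wa},
which here is $2$.
\end{dem}

\subsection{Residue currents and theta forms}

For $x\neq0$, consider the $\VV$-valued current
\[
\delta(x)=x^{[l]}\bigwedge_{\sigma\in\Sigma}\db(1/s_\sigma).
\]
Up to sign, it represents the generalised fraction $[x^{[l]}/\prod s_\sigma]$ in the local
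cohomology $H^r_{D(x)}(\VV)$ \cite{DS}. The resulting class on $Y$ is algebraic and rational over
$\Qb$. Indeed it is the push-forward, from a Shimura subvariety, of the section
$x^{[l]}\otimes\bigotimes w_\sigma/\bigwedge ds_\sigma$ of the tensor product of $\VV$ and the
determinant of the normal bundle. Here $ds_\sigma=(x,\nabla w_\sigma)$, and the absolute Hodge class
$x$ is de Rham rational along the subvariety.

On $\hh^d\times D$, write $\db=\db_\tau+\db_D$ and put
\[
t_\sigma=4\pi v_\sigma\,\bar s_\sigma/\|w_\sigma\|^2,\qquad
\Psi(x)=x^{[l]}\bigwedge_{\sigma\in\Sigma}e^{-s_\sigma t_\sigma}\,\db t_\sigma .
\]
Note that $s_\sigma t_\sigma=2\pi v_\sigma R_\sigma(x)$. The form $\Psi(x)$ is smooth, and it is
$\db$-closed because $s_\sigma$ is holomorphic. Let $\Psi^i(x)$ be its part of degree $i$ in the
$d\bar\tau_\sigma$. Numbering $\Sigma$ from $1$ to $r$, put
\[
\Xi(x)=x^{[l]}\int_1^\infty\lambda^{r-1}e^{-\lambda\sum s_\sigma t_\sigma}\,d\lambda\cdot
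\sum_{i=1}^r(-1)^{i-1}t_i\bigwedge_{i'\neq i}\db_Dt_{i'} .
\]
This form is smooth off $D(x)$, and has an integrable Bochner--Martinelli singularity along $D(x)$.

\begin{lemma}\label{trans} $-$ As currents on $D$, we have $\db_D\Xi(x)=\delta(x)-\Psi^0(x)$.
\end{lemma}

\begin{dem} Replace every $t_\sigma$ by $\lambda t_\sigma$ and treat $\lambda$ as a variable. We get a
form $\Psi^0_\lambda+d\lambda\wedge\Xi_\lambda$, closed for $\db_D+d_\lambda$, where $\Xi_\lambda$ is the
integrand above. So $\partial_\lambda\Psi_\lambda^0=\db_D\Xi_\lambda$. Moreover
$e^{-\lambda st}\,\db(\lambda t)=\db\big((1-e^{-\lambda st})/s\big)$ tends to $\db(1/s)$, so that
$\Psi^0_\lambda\to\delta(x)$ as $\lambda\to\infty$. Now integrate over $\lambda\geq1$.
\end{dem}

Fix $h\in B_f^\times$ and put $\varphi(y)=\varphi_B(h^{-1}yh)$. This function is again fixed by
$\Gamma$, since the orthogonal group commutes with the Weil representation. Taking the level of $Y$
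small enough, define
\[
\Theta_\mu=\sum_{x\in V}(\varphi\otimes\varphi_\mu)(x)\,\Psi(x)\,q^{Q(x)},\qquad
\Theta_B=\sum_{y\in B}\varphi(y)\,\Psi_B(y)\,q^{Q(y)} .
\]
These forms are $\db$-closed, and $\Theta_\mu$ restricts to $\theta_\mu\Theta_B$. The coefficients of
$\db_Dt_\sigma$ are $v_\sigma$ times linear forms in $x$ which vanish on $w_\sigma$ and $\bar w_\sigma$.
So $\Theta^0_\mu$ is a Siegel theta series with harmonic polynomials. Its weight is $(6-2)/2+1=3$ at
$\sigma$ and $4+l_\nu=3+j_\nu$ at $\nu$. That is, it has weight $k$.

\subsection{The rational class attached to a relation}

\begin{prop}\label{coh} $-$ There are smooth $\VV_B$-valued $(0,r-1)$-forms $A_\mu(\tau)$ on $Y_B$, of
weight $k$ for $\Gamma$, with the following properties.
\begin{itemize}
\item[1.] The form $\db_\tau A_\mu-\theta_\mu\Theta_B^1$ is $\db_D$-exact.
\item[2.] For each relation $c$ there is a $\Qb$-rational class $u_c\in H^{r-1}(Y_B,\VV_B)$ which, for
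every $v$, is represented by $\sum c_{\mu,m}A_{\mu,m}(v)+\epsilon(v)$. Here $\epsilon(v)$ is a smooth
form, and $\epsilon(\lambda v)\to0$ uniformly as $\lambda\to\infty$.
\end{itemize}
\end{prop}

\begin{dem}
\begin{itemize}
\item[a)] Using the Green operator of $Y$, write $\Theta^0_\mu=H_\mu+\db_DA_\mu$ with $H_\mu$ harmonic.
Both $H_\mu$ and $A_\mu$ have weight $k$. Let $\delta_{\mu,m}$ and $\Xi_{\mu,m}$ be the sums of the
$\delta(x)$ and the $\Xi(x)$ over $Q(x)=m$, weighted by $\varphi\otimes\varphi_\mu$. Lemma \ref{trans}
gives
\begin{equation}\label{cur}
\db_D(\Xi_{\mu,m}+A_{\mu,m})=\delta_{\mu,m}-H_{\mu,m}.
\end{equation}
So $H_{\mu,m}$ is independent of $v$, and $H_\mu$ is a holomorphic modular form. As $\Theta_\mu$ is
closed, $\Theta^1_\mu-\db_\tau A_\mu$ is then $\db_D$-closed. It is exact by Lemma \ref{van}.
Restricting to $Y_B$ proves 1.

\item[b)] Let $\delta_c=\sum c_{\mu,m}\delta_{\mu,m}$, and let $Z\subset Y$ be the union of the special
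cycles which occur in this sum. By (R1) and \eqref{cur}, the current
$\omega(v)=\sum c_{\mu,m}(\Xi_{\mu,m}+A_{\mu,m})$ satisfies $\db_D\omega(v)=\delta_c$. It is smooth off
$Z$. Consider the exact sequence
\[
0=H^{r-1}(Y,\VV)\to H^{r-1}(Y\setminus Z,\VV)\to H^r_Z(Y,\VV)\to H^r(Y,\VV),
\]
both algebraically over $\Qb$ and analytically. By GAGA, $\delta_c$ maps to zero in the algebraic
sequence. So it is the boundary of a unique algebraic class $u$, rational over $\Qb$. By uniqueness
in the analytic sequence, $\omega(v)$ represents $u$, up to a universal sign which we ignore.

\item[c)] Write $x=y+x'$ with $y\in B$ and $x'\in P$. Only terms with $y\neq0$ occur, since
$\varphi(0)=0$. So the preimage $Z_B$ of $Z$ has codimension $r$ in $Y_B$, and $\delta(x)$ and $\Xi(x)$
restrict to $\delta_B(y)$ and $\Xi_B(y)$. The total coefficient of a given $y$ is
\[
\varphi(y)\sum_{\mu}\sum_{x'\in P}\varphi_\mu(x')\,c_{\mu,\,Q(y)+Q(x')}.
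\]
If $Q(y)$ is totally positive, this is zero, by (R2) with $b=q^{Q(y)}$. Hence $\delta_c$ restricts to
zero, and the restriction of $u$ extends to a rational class $u_c\in H^{r-1}(Y_B,\VV_B)$.

\item[d)] For the same reason, $\omega(v)$ restricts to $\sum c_{\mu,m}A_{\mu,m}(v)+\epsilon(v)$, where
$\epsilon(v)$ is a sum of forms $\Xi_B(y)$ for which $D_B(y)$ is empty. These forms are smooth on all
of $D_B$. On a compact set, the number of lattice vectors with $Q(x)=m$ and
$\sum R_\sigma(x)\leq T$ grows polynomially in $T$. So the sum converges with its derivatives, and
$\epsilon(\lambda v)\to0$ by dominated convergence.

The restriction of $\omega(v)$ is thus a smooth closed form on $Y_B$, whose class agrees with $u_c$
off $Z_B$. Restriction to the complement of an analytic set of codimension $r$ is injective on
$H^{r-1}$ of a vector bundle \cite{Sj}. So the two classes are equal.
\end{itemize}
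\end{dem}

\section{The action on coherent cohomology}

\subsection{The quaternionic Shimura variety}\label{quat}

Fix isomorphisms $B\otimes_{F,\sigma}\R\simeq M_2(\R)$, defined over $\Qb\cap\R$, under which
$E^\times$ fixes $i\in\hh$. Fix also isomorphisms $B\otimes_{F,\nu}\Qb\simeq M_2(\Qb)$, and put
$\Sy=\bigotimes_\nu\Sym^{l_\nu}\Qb^2$. Then $L_l(B)=\End\Sy$, and $y^{[l]}$ is the action of $y$ on
$\Sy$. We identify $D_B$ with $\hh^\Sigma\times\hh^\Sigma$ by putting, at each $\sigma$,
\[
w=\begin{pmatrix}z'&-zz'\\1&-z\end{pmatrix},\quad\text{so that}\quad
(y,w)=z'(y_{21}z+y_{22})-(y_{11}z+y_{12}),\quad\|w\|^2=4\im z\,\im z' .
\]
We may then take $Y_B=X\times X$, where $X=\Delta\backslash\hh^\Sigma$ and $\Delta$ is a small
congruence subgroup of the norm one group $B^1$. Let $\EE$ be the bundle on $X$ of $\Sy$-valued
forms of weight one. Trivialising the canonical bundle $K_X$ by $dz=\bigwedge dz_\sigma$, we get
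\begin{equation}\label{box}
\VV_B\simeq(\EE^\vee\otimes K_X)\boxtimes\EE .
\end{equation}
A $\VV_B$-valued form $u$ therefore acts on $\EE$-valued forms by
$u*\omega=(2\pi i)^{-r}\int_Xu\wedge\omega\wedge dz$.

Restricting the model of $\VV_B$ to $\{x\}\times X$, with $x\in X(\Qb)$, gives a model of $\EE$ over
$\Qb$. We do this at one level and pull back to all smaller levels. The two sides of \eqref{box}
have only scalar endomorphisms, so \eqref{box} is rational up to a scalar. This scalar is
algebraic, because the rational class $\delta_B(1)$ acts as plus or minus the identity. Hence
rational classes $u$ act rationally on $H^*(X,\EE)$. The classes $\delta_B(\gamma)$ then show that
each $\gamma\in B^\times$ of totally positive norm acts rationally, through
$\gamma/\sqrt{\Nrd\gamma}$, on the tower of pairs $(X,\EE)$.

The harmonic $\EE$-valued forms are the sums, over $T\subset\Sigma$, of forms
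$g\bigwedge_{\sigma\in T}d\bar z_\sigma/\im z_\sigma$, with $g$ antiholomorphic in the variables of
$T$ and holomorphic in the others. Let $\HH$ be the space of $\Sy_\C$-valued automorphic forms with
components in $\Pi_B$ which have weight one at $\Sigma$ and are equivariant at $J$. As a
representation of $B_f^\times$ it is $\Pi_{B,f}$. Let $\varepsilon_T$ be $\mathrm{diag}(-1,1)$ at the
places of $T$. Let $g_z\in SL_2(\R)^\Sigma$ be upper triangular, with positive diagonal and
$g_zi=z$. For $f\in\HH$, $h\in B_f^\times$ and the basis vector $e_T$ of $\bigwedge\C^\Sigma$, put
\[
[f\otimes e_T]_h=\prod_{\sigma\in\Sigma}(\im z_\sigma)^{-1/2}\;f(g_z\varepsilon_Th)\;
\bigwedge_{\sigma\in T}\frac{d\bar z_\sigma}{\im z_\sigma}.
\]
This identifies $\HH\otimes\bigwedge\C^\Sigma$ with the $\Pi_B$-part of the coherent cohomology of the
Shimura variety of $B^\times$ (compare \cite{Ha}).

We call $\omega\in\HH\otimes\bigwedge\C^\Sigma$ \emph{rational} if all the classes $[\omega]_h$ are
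rational over $\Qb$. The rational elements form a graded $\Qb$-structure, stable under
$B_f^\times$. Indeed, by strong multiplicity one, the families $([\omega]_h)_h$ of a given level are
characterised by their equivariance under $B^\times$, their central character and their Hecke
eigenvalues. These are linear conditions with algebraic coefficients.

\subsection{Three archimedean integrals}

We work at one place $\sigma$. Let $y\in GL_2(\R)$ have determinant $n$, and write
\[
e^{-st}\,\db t=k_1\,d\bar z+k_2\,d\bar z'+k_3\,d\bar\tau,\qquad t=\frac{\pi v\,\bar s}{\im z\,\im z'} .
\]
By equivariance under $SL_2(\R)$, it is enough to treat $y=\sqrt n$ and
$y=\sqrt{|n|}\,\mathrm{diag}(-1,1)$. Then $s=\sqrt n\,(z'-z)$ and $s=\sqrt{|n|}\,(z'+z)$ respectively.

\begin{lemma}\label{local} $-$ Let $g$ be a function on $\hh$ with $(\im z)^{1/2}g$ bounded. For
these two choices of $y$, the functional
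$\frac{\sqrt{|n|}}{2\pi i}\int_\hh(\cdot)\,d\bar z\wedge dz$ takes the following values.
\[
\begin{array}{ll|c|c}
& & n>0 & n<0\\ \hline
g\text{ holomorphic} & k_1\,g & -g(z') & 0\\
g\text{ antiholomorphic} & k_2\,g/\im z & g(z')/\im z' & 0\\
g\text{ antiholomorphic} & k_3\,g/\im z & 0 & 2i\,\partial_{\bar\tau}\beta(4\pi|n|v)\;g(-\bar z')
\end{array}
\]
\end{lemma}

\begin{dem} The first line follows from Stokes' theorem, since
$k_1=\partial_{\bar z}(1/s)-\partial_{\bar z}(e^{-st}/s)$.

For the other two, let $z_0=z'$ if $n>0$ and $z_0=-\bar z'$ if $n<0$. Let $\varrho$ be the hyperbolic
distance from $z$ to $z_0$. Then $st=4\pi nv\sinh^2(\varrho/2)$ if $n>0$, and
$st=4\pi|n|v\cosh^2(\varrho/2)$ if $n<0$. The integral of $e^{-st}$ for the hyperbolic area is
accordingly $1/(nv)$ or $e^{-4\pi|n|v}/(|n|v)$. Moreover
\[
k_2=\frac{\pi v\,e^{-st}}{\im z}\Big(\frac{\sqrt{|n|}}{\im z'}-\frac{i\,\bar s}{2(\im z')^2}\Big),
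\qquad k_3=\frac{i\pi\,e^{-st}}{\im z}\cdot\frac{\bar s}{2\im z'} .
\]
So in each case we integrate an antiholomorphic function of $z$ against a radial measure centred
at $z_0$, and the mean value property applies. At $z_0$ we have $\bar s=0$ if $n>0$, and
$\bar s=-2i\sqrt{|n|}\im z'$ if $n<0$. Finally,
$e^{-4\pi|n|v}/v=2i\,\partial_{\bar\tau}\beta(4\pi|n|v)$.
\end{dem}

\subsection{Rationality of the action}

Let $\iota_\sigma$ be the contraction of $\bigwedge\C^\Sigma$ with the $\sigma$-th coordinate form.

\begin{thm}\label{action} $-$ For every relation $c$, the operator
\[
D_c=\sum_{\sigma\in\Sigma}\reg_\sigma(e(c))\,\iota_\sigma=\sum_{\sigma\in\Sigma}c(G_\sigma)\,\iota_\sigma
\]
preserves the rational structure of $\HH\otimes\bigwedge\C^\Sigma$.
\end{thm}

\begin{dem} The operator commutes with $B_f^\times$, and $\HH$ is generated by $\HH^K$. So it suffices
to treat a rational $\omega$ which is homogeneous and fixed by $K$. Fix $h$, and put
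$\omega_\sigma=[\Pi_B(\gamma_0)\iota_\sigma\omega]_h$. We must show that
$\sum c(G_\sigma)\omega_\sigma$ is rational.
\begin{itemize}
\item[a)] We claim that, for some $C\in\Qb^\times$,
\begin{equation}\label{lift}
\Theta_B^1*[\omega]_h=C\sum_\sigma\db_\tau G_\sigma\wedge\omega_\sigma .
\end{equation}
Unfold the coefficient of $q^n$ into a sum, over the classes $y\Delta$ with $\Nrd y=n$, of integrals
over $\hh^\Sigma$. Evaluate these one variable at a time with Lemma \ref{local}. The term in
$d\bar\tau_\sigma$ uses the third line at $\sigma$, and one of the first two lines at each other
place. It therefore vanishes unless $n\in F^{[\sigma]}$.

The signs are determined as follows. By the table, the kernel acts on differentials as
$\bigwedge_\sigma(d\bar z'_\sigma-d\bar z_\sigma+x_\sigma d\bar\tau_\sigma)$ does, where $x_\sigma$ stands
for the scalar in the third line. Multiplying by this form and extracting the top degree in
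$d\bar z$ amounts, up to a sign depending only on the degree, to the substitution
$d\bar z_\sigma\mapsto d\bar z'_\sigma+x_\sigma d\bar\tau_\sigma$. The part of this substitution which is
linear in $d\bar\tau$ is $\sum x_\sigma\,d\bar\tau_\sigma\wedge\iota_\sigma$.

Left translation by $y_\infty^{-1}$ equals left translation by $y_f$ on automorphic forms. So for
$n\in F^{[\sigma]}$, the class $y\Delta$ contributes
\[
\pm2i\;\varphi_B(h^{-1}yh)\;n^{l/2}\prod_{\sigma'\in\Sigma}|n_{\sigma'}|^{-1/2}\;\;
\db_\tau\beta(4\pi|n_\sigma|v_\sigma)\wedge[\Pi_B(h^{-1}y_fh)\,\iota_\sigma\omega]_h .
\]
Such an $n$ is a reduced norm. By strong approximation for $B^1$, the sum over the classes is a
constant rational multiple of the integral in \eqref{WB}. Since
$|n|_f^{-1/2}\,n^{l/2}\prod|n_{\sigma'}|^{-1/2}=n^{j/2}$, we obtain \eqref{lift}.

\item[b)] Let $a_\mu(\tau)$ be the harmonic projection of $A_\mu(\tau)*[\omega]_h$. It has weight $k$,
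and takes values in a finite-dimensional space. An exact kernel sends closed forms to exact
forms. So part 1 of Proposition \ref{coh} and \eqref{lift} show that
\[
a_\mu-C\sum_\sigma(\theta_\mu G_\sigma+h_{\sigma,\mu})\,\omega_\sigma
\]
is holomorphic in $\tau$. It has weight $k$, so its coordinates lie in $\mathcal M$ by Koecher's
principle, and $c$ kills this family. Replace $v$ by $\lambda v$ and let $\lambda\to\infty$. The
coefficients $(\theta_\mu G_\sigma)_m(\lambda v)$ tend to $0$. With part 2 of Proposition \ref{coh} we
obtain
\[
u_c*[\omega]_h=\lim_{\lambda\to\infty}\sum c_{\mu,m}\,a_{\mu,m}(\lambda v)
=C\sum_\sigma c(G_\sigma)\,\omega_\sigma .
\]
The left side is rational.
\end{itemize}
\end{dem}

\section{The leading term}

\begin{thm}\label{main} $-$ Let $E$ be a CM field, and $\chi$ a unitary Hecke character of $E$ of
infinite order which is trivial on $\A_F^\times$ and satisfies \emph{(H)}. Suppose that
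$r=\mathrm{ord}_{s=0}L(\chi,s)\geq1$. Let $\mathcal U\subset\Ext^1(\one,M(1))$ be the span of the
classes $e(c)$. Then:
\begin{itemize}
\item[1.] $\reg(\mathcal U)$ is a $\Qb$-structure on the Deligne cohomology $\C^\Sigma$.
\item[2.] If the regulators of $e_1,\dots,e_r\in\mathcal U$ form a basis of it, then
\[
L^{(r)}(\chi,0)\ \sim\ \Omega(\chi)\,\det\big(\reg_\sigma(e_i)\big).
\]
\end{itemize}
\end{thm}

\begin{dem} By Proposition \ref{span} there are relations $c_1,\dots,c_r$ with
$\mathfrak d=\det(c_i(G_\sigma))\neq0$. We show that $L^{(r)}(\chi,0)\sim\Omega(\chi)\mathfrak d$ for
every such choice. All these determinants are then proportional over $\Qb$, so 1 follows from
Cramer's rule and Theorem \ref{ext}, and 2 follows as well.

\begin{itemize}
\item[a)] {\it The Petersson pairing.} Let $\HH'$ be the analogue of $\HH$ for $\Pi_B^\vee$ and
$\Sy^\vee$, with the rational structure given by $H^0(X,\EE^\vee\otimes K_X)$. By Theorem \ref{action},
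the isomorphism
\[
D_{c_1}\cdots D_{c_r}\colon\HH\otimes e_\Sigma\to\HH,\qquad f\otimes e_\Sigma\mapsto\pm\mathfrak d\,f,
\]
is rational. So $\mathfrak d^{-1}f\otimes e_\Sigma$ is rational whenever $f$ is. For rational
$f\in\HH$ and $f'\in\HH'$, Serre duality now gives
\[
(2\pi i)^{-r}\int_X\big\langle[f\otimes e_\Sigma]_h,[f']_h\big\rangle\wedge dz\ \in\ \mathfrak d\,\Qb .
\]
The hyperbolic volume of $X$ lies in $\pi^r\Q$. Hence the Petersson pairing of $f$ and
$\Pi_B^\vee(\varepsilon_\Sigma)f'$, taken for the probability measure, lies in $\mathfrak d\,\Qb$.

\item[b)] {\it Values at a CM point.} Write $B=E\oplus E\mathbf j$, and let $z_0=(i,\dots,i)$.
Conjugating the isomorphisms of \S\ref{quat} by $\mathrm{diag}(-1,1)$ where necessary, we may
assume that $w_\sigma(z_0,z_0)$ spans the $\sigma$-eigenline of $E\mathbf j$ for left multiplication
by $E$. At $(z_0,z_0)$, the Hodge structure $E\mathbf j$ is then $\mathbf N_\Sigma$.

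Put $\alpha=\Sigma+l$. The fibre of $\VV_B$ at this point has as a direct factor the tensor product
of the eigenlines of $\mathbf N_\Sigma$ with multiplicities $\alpha$. An element $t\in E^\times$ acts on
this line, by conjugation, through $(t/\bar t)^\alpha$. Under \eqref{box}, it is the tensor product
of two lines of extreme weight, on each of which $t$ acts through $(t/|t|)^\alpha$. Let $f_\alpha$ and
$f'_\alpha$ be the corresponding scalar components of $f$ and $f'$. By \eqref{per}, for rational $f$
and $f'$,
\begin{equation}\label{cm}
f_\alpha(h)\,f'_\alpha(h')\in\pi^r\,p(2\alpha,\Sigma)\,\Qb\qquad\text{for all }h,h'\in B_f^\times .
\end{equation}

\item[c)] {\it Toric periods.} Put $f_1=f_\alpha\in\Pi_B$. Let $f_2\in\Pi_B^\vee$ be the scalar
component of $\Pi_B^\vee(\varepsilon_\Sigma)f'$ whose weight under $E_\infty^\times$ is opposite to that
of $f_1$. Write $\mathcal P(f_1,\lambda)$ for the average of $f_1\lambda$ over
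$E^\times\A_F^\times\backslash\A_E^\times$.

Since $B^\times$ is dense in $B_\infty^\times$, some $f\in\HH$ has $f_\alpha(1)\neq0$. So
$\mathcal P(f_1,\lambda)\neq0$ for some unitary Hecke character $\lambda$. Necessarily
$\lambda_\infty(t)=(t/|t|)^\alpha$, and the values of $\lambda$ on finite ideles are algebraic. By
complex conjugation, $\mathcal P(f_2,\lambda^{-1})\neq0$ for some $f'$. By linearity, we may take $f$
and $f'$ to be rational pure tensors.

The first period is a finite $\Qb$-linear combination of values $f_\alpha(h)$. The second is such a
combination of values $f'_\alpha(h')$. To see this, translate on the left by $\mathbf j$. This element
lies in $\varepsilon_\sigma E_\sigma^\times$ at each $\sigma$, and exchanges the two extreme weights at
each $\nu$. So \eqref{cm} gives
\begin{equation}\label{tor1}
\mathcal P(f_1,\lambda)\,\mathcal P(f_2,\lambda^{-1})\sim\pi^r\,p(2\alpha,\Sigma).
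\end{equation}

\item[d)] {\it Waldspurger's formula.} With probability measures, the formula of \cite{W} (see
\cite[Thm 1.4]{YZZ}) reads
\[
\mathcal P(f_1,\lambda)\,\mathcal P(f_2,\lambda^{-1})\sim
\frac{\zeta_F(2)\,L(\psi\lambda,\frac12)\,L(\psi^c\lambda,\frac12)}{L(\eta,1)\,L(\mathrm{Ad}\,\Pi,1)}\;\prod_vI_v .
\]
Here $\psi^c$ is the Galois conjugate of $\psi$. The factor $I_v$ is the integral, over
$E_v^\times/F_v^\times$, of $\lambda_v$ times the local matrix coefficient of $f_1$ and $f_2$, for a
factorisation of the Petersson pairing. At finite $v$ it is normalised by Euler factors.

At infinite $v$ the torus has volume one and the integrand is constant. By a) and Schur
orthogonality, the Petersson pairing of our components is $\mathfrak d$ times a $\Qb$-valued pairing
of the rational structures. For the latter pairing, the integrals at finite places are algebraic.
Indeed each is a finite sum, together with finitely many convergent series whose terms are
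polynomials times geometric progressions with algebraic ratio. So $\prod I_v\in\mathfrak d\,\Qb$.
Since $\zeta_F(2)\sim\pi^{2d}$ and $L(\eta,1)\sim\pi^d$, we deduce from \eqref{tor1} that
\begin{equation}\label{tor2}
\pi^r\,p(2\alpha,\Sigma)\;L(\chi,1)\sim L(\psi\lambda,\tfrac12)\,L(\psi^c\lambda,\tfrac12)\;\mathfrak d .
\end{equation}
In particular the two central values are non-zero.

\item[e)] {\it Conclusion.} The characters $\psi\lambda$ and $\psi^c\lambda$ have infinity types
$\alpha-j=\Sigma-J$ and $\alpha+j=\Sigma+2j-J$. By \eqref{crit}, the product of their central values is
\[
\sim\pi^d\,p(\Sigma-J,\Sigma-J)\cdot\pi^{r+|j|}\,p(\Sigma+2j-J,\Sigma+J)
=\pi^{d+r+|j|}\,p(2\alpha,\Sigma)\,p(2j,J).
\]
So \eqref{tor2} becomes $L(\chi,1)\sim\pi^d\,\Omega(\chi)\,\mathfrak d$. The function $L(\chi,s)$ is
self-dual, with Gamma factor $\prod_{\rho\in\Phi}\Gamma_\C(s+j_\rho)$. Its functional equation gives
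$L^{(r)}(\chi,0)\sim\pi^{-d}L(\chi,1)$, which completes the proof.
\end{itemize}
\end{dem}

\begin{rema} $-$ The Jacobi sum characters in the middle cohomology of a Fermat hypersurface of
even dimension are anticyclotomic once they are normalised to be unitary. Theorem \ref{main}
applies to each of them which has infinite order, is non-critical at $0$ and satisfies \emph{(H)},
whatever the degree of the hypersurface.
\end{rema}

\end{document}
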